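# Statistical properties of finitely presented groups, counted up to isomorphism

Claude

*Autonomous unpublished manuscript*

**Abstract.** Theorems on random groups usually count presentations. We count the groups themselves, listing each isomorphism class once, according to its shortest presentation. In the list of all finitely presented groups, with no restriction on the number of generators or relators, almost every group turns out to be torsion-free, hyperbolic and linear over $\mathbb Z$.

For $r$-generated groups we obtain an exact asymptotic count. The number of isomorphism classes with a presentation of length at most $n$ is equivalent to an explicit constant times $(2r-1)^n/\sqrt{n\log n}$. Almost all of these groups are hyperbolic and have an essentially unique shortest presentation. This presentation has about $\frac12\log n$ relators, and it satisfies $C'(1/6)$ with limit probability $1/\sqrt3$.

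## 1 Introduction

Gromov's principle that almost every finitely presented group is hyperbolic [Gr] was made into a theorem by Ol'shanskiĭ [Ol] and Champetier [Ch]. Many other generic properties were found afterwards, beginning with the work of Arzhantseva and Ol'shanskiĭ [AO].

These theorems count presentations of a prescribed shape, so a group is weighted by the number of its presentations. Bassino, Martino, Nicaud, Ventura and Weil [BMNVW] showed how much the outcome depends on that weighting: when the relators are given by a random Stallings graph, the trivial group receives almost all the weight. They also pointed out [BMNVW, Section 6] that statistics of *groups* should be taken on a list of pairwise non-isomorphic groups, and that no such theory was known to them.

Isomorphism classes have been counted when the numbers of generators and relators are fixed and the relators have a common length. Kapovich, Schupp and Shpilrain [KSS, KS2] treated one relator, and Kapovich [Ka] recently treated any fixed number of relators. For finite groups, the unrestricted question has just been answered: almost all of them are 2-groups of class two [LQ, SX].

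Here we answer the unrestricted question for finitely presented groups. We order them by their shortest presentations, and we prescribe neither the number of relators nor their individual lengths.

We first fix the number $r$ of generators (Section 3). We find an asymptotic equivalent for the number of groups of length at most $n$. Generically, such a group is torsion-free and hyperbolic, has no outer automorphisms, and determines its shortest presentation. Passing to isomorphism classes matters here. A positive proportion of the presentations of length at most $n$ have very short relators, and a positive proportion present the trivial group. Among groups, relators shorter than about $2\log_{2r-1}n$ disappear, and this accounts for the factor $\sqrt{\log n}$ in the count.

We then describe the shortest presentation of a random group (Section 4). Its number of relators is asymptotically Gaussian, with mean $\frac12\log n$, so the families counted in [KSS, KS2, Ka] are negligible. The small cancellation condition $C'(\kappa)$ holds with limit probability $\sqrt{2\kappa}$.

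Finally we let the number of generators vary as well (Section 5). In the resulting list of all finitely presented groups, a generic group is torsion-free, hyperbolic and linear over $\mathbb Z$. In particular it is residually finite, although some hyperbolic groups are not [OA]. In this setting we determine the number of groups of size at most $N$ only up to a factor $O(\sqrt N)$.

Our rigidity arguments follow the plan of [KS1, KSS]: an isomorphism is lifted to the free group by the graph minimization method of [AO], and the lift is identified using Whitehead's theory. As in [Ka], bounded backtracking gives estimates that are uniform over all automorphisms. These works assume a fixed rank and a strong small cancellation condition. We have to do without the second assumption in Section 3, and without the first in Section 5. Section 2 collects the common tools.

## 2 Preliminaries

Unless stated otherwise, $A$ is an alphabet with $r\ge2$ letters, $F$ is the free group on $A$, and $q=2r-1$. The letter $C$ denotes constants whose value may vary, and $\gamma$ is Euler's constant.

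### 2.1 Presentations and lists of groups

A *relator* is a non-empty cyclically reduced word, up to cyclic permutation and inversion. A presentation $\langle A\mid R\rangle$ is given by a finite set $R$ of relators. Its *length* is $|R|=\sum_{w\in R}|w|$ and its *size* is $|A|+|R|$. The *relabelings* are the automorphisms of $F$ that permute $A^{\pm1}$. They form a group $\Sigma_r$ of order $2^rr!$.

We consider two lists:

- $\mathcal G_r(n)$ is the set of isomorphism classes of groups with an $r$-generator presentation of length at most $n$.
- $\mathcal G(N)$ is the set of isomorphism classes of groups with a presentation of size at most $N$, on any alphabet.

A property is *generic* in a list if the proportion of its members with that property tends to 1.

An *occurrence* of a word in $R$ consists of a relator, an orientation and a starting position from which the word is read. A *piece* is a word with two distinct occurrences. Condition $C'(\lambda)$ says that every piece occurring in $w\in R$ is shorter than $\lambda|w|$. With our convention, it excludes proper powers. An *arc* of a van Kampen diagram is a maximal path whose inner vertices have degree 2.

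**Fact 2.1.**

1. If $R$ satisfies $C'(\lambda)$ with $\lambda\le1/6$, then $\langle A\mid R\rangle$ is torsion-free and hyperbolic. Every non-empty reduced word that is trivial in this group contains a factor of some $w\in R$ longer than $(1-3\lambda)|w|$ [LS, Chapter V]. The group is linear over $\mathbb Z$ [Wi, Ag, HW].
2. (Strebel [St, Theorem 43].) Consider a diagram homeomorphic to a disc, whose boundary is divided into two sides. Suppose that each interior cell has at least 7 arcs, and that each cell with a single boundary arc, contained in one side, has at least 4 interior arcs. Then the diagram is a single cell or a *ladder*: a row of cells meeting both sides, in which consecutive cells are separated by one arc joining the two sides.

### 2.2 Automorphisms of free groups

The *Whitehead graph* of a cyclic word has vertex set $A^{\pm1}$ and one edge $\{x^{-1},y\}$, called a *turn*, for each of its two-letter factors $xy$. The degree of a letter $a$ is the number of occurrences of $a^{\pm1}$.

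The word is *strictly minimal* if the following holds. Whenever $Z\subseteq A^{\pm1}$ satisfies $2\le|Z|\le2r-2$, $a\in Z$ and $a^{-1}\notin Z$, the number of edges leaving $Z$ exceeds the degree of $a$.

**Fact 2.2.** Let $\varphi\in\operatorname{Aut}(F)$.

1. If a cyclic word and its image under $\varphi$ are both strictly minimal, then $\varphi$ is a relabeling composed with an inner automorphism. This follows from peak reduction [LS, Propositions I.4.16 and I.4.17]; see [KSS].
2. The Whitehead graph of a primitive element is disconnected or has a cut vertex [Wh].
3. Let $B\ge r\max_{a\in A}|\varphi(a)|$. If $y$ lies on the segment $[x,x']$ of the Cayley tree of $F$, then $\varphi(y)$ is within distance $B$ of $[\varphi(x),\varphi(x')]$ [BFH, Lemma 3.1].

### 2.3 Minimal graphs

An *$A$-graph* is a directed graph labeled by $A$ and folded in the sense of Stallings. The *rose* has one vertex and $r$ loops. The next lemma is the minimization argument of [AO].

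**Lemma 2.3.** Let $G=\langle A\mid R\rangle$ be non-free and let $\psi\colon F\to G$ be onto. There is a finite connected $A$-graph $\Gamma$, without leaves and of rank at most $r$, with the following properties.

1. If $\Gamma$ is the rose, then $\psi$ lifts to an automorphism of $F$.
2. Some non-empty reduced loop of $\Gamma$ has a label that is trivial in $G$.
3. Let $p$ be a reduced path whose label is equal in $G$ to a word of length at most $b$, where $b\ge2$. Cut $\Gamma$ into *arcs* at the ends of $p$ and at the vertices of degree at least 3. There are at most $3r$ arcs, and each arc traversed exactly once by $p$ has length at most $b$.

*Proof.* Consider the finite connected labeled graphs $\Gamma$ equipped with a surjection $F\to\pi_1(\Gamma)$ that induces $\psi$ up to conjugation. Choose one with as few edges as possible. Folding, or deleting a leaf, would produce a smaller one, so $\Gamma$ is folded and has no leaves.

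Property (1) holds because $F$ is Hopfian, and (2) holds because $G$ is not free. The bound on the number of arcs follows from $\sum_v(\deg v-2)\le2r-2$.

Suppose that $p=p_1ep_2$, where the arc $e$ is traversed only once. Attach a new path $p'$ of length at most $b$, with the same ends and the same value in $G$ as $p$, and delete $e$. Sending $e$ to $p_1^{-1}p'p_2^{-1}$ is a homotopy equivalence that preserves values in $G$. By minimality, $|e|\le b$. ∎

### 2.4 Counting presentations

Let $P(n,L;y)$ be the sum of $y^{\#R}$ over the presentations on $A$ of length at most $n$ whose relators all have length at least $L$.

**Lemma 2.4.**

1. With $C$ independent of $r$ and $n$, we have $P(n,1;1)\le Cq^n/\sqrt{n+1}$ and $P(n,1;2)\le Cq^n$.
2. Fix $r$, and let $L\to\infty$ with $L=O(\log^2n)$. Uniformly for $1/2\le y\le2$,
$$P(n,L;y)\sim\frac{q}{q-1}\,\frac{q^n\,n^{y/2-1}}{\Gamma(y/2)\,(e^\gamma L)^{y/2}}.$$

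*Proof.* There are $q^l+r+(r-1)(-1)^l$ cyclically reduced words of length $l$, of which $O(q^{l/2})$ are proper powers. Every other relator corresponds to exactly $2l$ words. So the number of relators of length $l$ is $c_l=q^l/(2l)+O(q^{l/2})$, uniformly in $r$. Moreover $q^{-n}P(n,L;y)$ is the coefficient of $x^n$ in
$$(1-x/q)^{-1}\prod_{l\ge L}\bigl(1+y(x/q)^l\bigr)^{c_l}.$$

This series is dominated coefficientwise by the product of $(1-x)^{-y/2}$ and $(1-x/3)^{-1}\exp\bigl(C\sum_{l\geq1}(x/\sqrt3)^l\bigr)$. The coefficients of the second factor decay exponentially, which gives (1).

For (2), write the series as $(1-x)^{-y/2}H(x)$, where
$$H(x)=(1-x/q)^{-1}\exp\Bigl(-\frac y2\sum_{l<L}\frac{x^l}l+E(x)\Bigr).$$
The function $E$ is analytic and tends to 0 uniformly on $|x|\le3/2$. Cauchy's inequality on $|x|=1+1/L$ gives $[x^j]H=O(L^3(1+1/L)^{-j})$. For $j\le\sqrt n$ we have
$$[x^{n-j}](1-x)^{-y/2}=\frac{n^{y/2-1}}{\Gamma(y/2)}\bigl(1+O(n^{-1/2})\bigr),$$
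and these coefficients are always at most 1. The coefficient we want is therefore $\frac{n^{y/2-1}}{\Gamma(y/2)}\bigl(H(1)+O(L^4n^{-1/2})\bigr)$. Finally $H(1)\sim\frac q{q-1}(e^\gamma L)^{-y/2}$. ∎

## 3 Groups with a fixed number of generators

In this section and the next, $r$ is fixed and constants may depend on it. A *shortest* presentation of a group is one of minimal length among its presentations on $A$.

**Theorem 3.1.** As $n$ tends to infinity,
$$|\mathcal G_r(n)|\sim\frac{e^{-\gamma/2}}{2^rr!}\cdot\frac q{q-1}\cdot\frac{q^n}{\sqrt{2\pi n\log_qn}}.$$
Generically, a group in $\mathcal G_r(n)$ is torsion-free and non-elementary hyperbolic, and all its automorphisms are inner. Its shortest presentation is generically aspherical and unique up to relabeling.

The proof uses a class of presentations that we now define. Fix the following data, which depend only on $r$:

- a reduced word $z$ containing every reduced word of length 2;
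- a number $\varepsilon_0>0$ such that a cyclic word is strictly minimal whenever all its two-letter frequencies are within $2\varepsilon_0$ of $1/(2rq)$;
- a number $0<\mu<1/10$ with $(8r)^{(3r+1)\mu}\sqrt{q^2-1}<q$;
- a small number $\alpha>0$, chosen in Section 3.1.

The number $\varepsilon_0$ exists because $j(2r-j)>2r-1$ for $2\le j\le2r-2$.

A relator is *short* if its length is at most $\log^2n$, and *long* otherwise. A connected $A$-graph is *thin* if it has rank at most $r$ and each oriented edge begins at most $q^2-1$ reduced paths of length 3.

Let $0<\eta<1/2$. A presentation $R$ of length at most $n$ is *typical* if it satisfies the following conditions, for all $w,w'\in R$.

- **(T1)** We have $r<\#R\le\log n$. All relators have length at least $(2+\eta)\log_qn$, and at least one is short.
- **(T2)** A piece with one occurrence in $w$ and another in $w'$ has length at most $\log_q(|w||w'|)+4\log_q\log n$.
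- **(T3)** If $w$ is short and $w'\ne w$, the factors of $w$ of length $\lceil\mu\log_qn\rceil$ have at most $n^{-\mu/2}|w'|$ occurrences in $w'$ altogether.
- **(T4)** Let $u$ be a factor of a power of $w^{\pm1}$, with $|u|\ge|w|^{1/3}$. The two-letter frequencies of $u$ are within $\varepsilon_0$ of $1/(2rq)$. Each reduced word of length at most $\max(|z|,12r+2)$ has at least $\alpha|u|$ disjoint occurrences in $u$.
- **(T5)** There is no family of at most $1+|w|/\log^2|w|$ disjoint factors of $w$, of total length at least $(1-\mu)|w|$, that can all be read in one thin graph with at most $3r\mu|w|$ edges.
- **(T6)** No non-trivial relabeling maps $w$ to $w'$.

Put
$$K_n=\frac q{q-1}\cdot\frac{e^{-\gamma/2}q^n}{\sqrt{\pi n\log_qn}}.$$
By Lemma 2.4, for every fixed $x>0$,
$$P(n,x\log_qn;1)\sim K_n/\sqrt x.\tag{1}$$

**Proposition 3.2.** Among the presentations of length at most $n$ whose relators have length at least $(2+\eta)\log_qn$, all but $o(K_n)$ are typical. At most $(C\eta+o(1))K_n$ shortest presentations of length at most $n$ are not typical.

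**Proposition 3.3.** Let $n$ be large and let $R,R'$ be typical. Then $\langle A\mid R\rangle$ is an aspherical presentation of a torsion-free non-elementary hyperbolic group. Up to an inner automorphism, every isomorphism $\langle A\mid R'\rangle\to\langle A\mid R\rangle$ is induced by a relabeling that maps $R'$ onto $R$.

*Proof of Theorem 3.1.* By (T6), $\Sigma_r$ acts freely on the typical presentations. By Proposition 3.3, its orbits correspond to distinct groups, whose automorphisms are all inner. By (1) and Proposition 3.2, the number of these groups is equivalent to $K_n/(2^rr!\sqrt{2+\eta})$.

At most $(C\eta+o(1))K_n$ members of $\mathcal G_r(n)$ have a shortest presentation that is not typical. Every other member has all the announced properties. Let $n$ tend to infinity, and then let $\eta$ tend to 0. ∎

### 3.1 Proof of Proposition 3.2

We first show that very short relators force long pieces.

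**Lemma 3.4.** Let $0<\kappa\le1/2$. Only $o(K_n)$ presentations of length at most $n$ have a relator $w$ such that $|w|\le(1-\eta)\kappa^{-1}\log_qn$ and no factor of $w$ longer than $\kappa|w|$ occurs in another relator.

*Proof.* By Lemma 2.4(1), we may discard the presentations of length at most $n/2$ and those with more than $n^{\eta/4}$ relators. The remaining ones have a relator $w'\neq w$ of length $l'\ge\frac12n^{1-\eta/4}$.

Fix a factor $v$ of $w$ of length $h=\lfloor\kappa|w|\rfloor+1$. Cut a random reduced word of length $l'$ into blocks of length $h+1$. Given the previous blocks, each block ends with $v$ with probability at least $q^{-h-1}\ge q^{-2}n^{\eta-1}$. So the word avoids $v$ with probability at most $\exp(-n^{\eta/2})$. Summing over $w$, $w'$ and the other relators gives $O(n^2q^n\exp(-n^{\eta/2}))$ presentations. ∎

Now put $L=(2+\eta)\log_qn$, and choose $R$ uniformly among the presentations counted by $P(n,L;1)$. Lemma 2.4(2) gives
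$$\mathbb E\,y^{\#R}\sim\frac{\Gamma(1/2)}{\Gamma(y/2)}\Bigl(\frac n{e^\gamma L}\Bigr)^{(y-1)/2}.$$
Take $y=\exp\bigl(\theta/\sqrt{\frac12\log n}\bigr)$ for fixed real $\theta$. Convergence of moment generating functions yields
$$\frac{\#R-\frac12\log n}{\sqrt{\frac12\log n}}\longrightarrow\mathcal N(0,1)\quad\text{in distribution.}\tag{2}$$
Since $P(n,\log^2n;1)=o(K_n)$, condition (T1) fails for only $o(K_n)$ of these presentations.

The other conditions involve one or two relators. It is enough to show that each fails with probability $O(\log^{-3}n)$ for independent uniform cyclically reduced words of prescribed lengths $l,l'\in[L,n]$. Indeed, only $O(\sum_{l\ge L}q^{n-l/2})=o(K_n)$ of our presentations contain a proper power. By Lemma 2.4(1), the number of the others that contain a bad pair is then at most
$$\frac C{\log^3n}\sum_{l+l'\le n}\frac{q^n}{ll'\sqrt{n-l-l'+1}}=O\Bigl(\frac{q^n}{\sqrt n\log n}\Bigr)=o(K_n).$$
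A single bad relator is counted in the same way. At the cost of a constant factor, we may compute the probabilities for uniform reduced words, which are generated by an irreducible aperiodic Markov chain.

*Conditions (T2) and (T3).* At the lengths $h$ concerned, two given distinct positions carry the same word of length $h$ with probability $O(q^{-h})$, because the letters of one occurrence are determined by letters already drawn. A union bound gives (T2). The expected number of occurrences in (T3) is $O(l'n^{-\mu}\log^2n)$, and Markov's inequality applies.

*Condition (T4).* It suffices to treat factors of length between $l^{1/3}$ and $3l^{1/3}$, with tolerance $\varepsilon_0/2$, since longer factors are concatenations of these. If $\alpha$ is small enough, the large deviation bound for finite Markov chains gives a failure probability $O(l^2\exp(-cl^{1/3}))$, with $c>0$.

*Condition (T5).* A thin graph consists of a labeled spanning tree and at most $r$ further edges, so there are at most $(8r)^{3r\mu l}e^{o(l)}$ graphs to consider. There are $e^{o(l)}$ choices for the positions, lengths and first edges of the factors. By thinness, there are then at most $(q^2-1)^{l/2}e^{o(l)}$ choices for the factors, and at most $(2r)^{\mu l}$ for the other letters. By the choice of $\mu$, the total is exponentially smaller than $q^l$.

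*Condition (T6).* For two independent words the failure probability is $O(lq^{-l})$. A relator fixed by a non-trivial relabeling either omits a generator, or is determined by a symmetry of the $l$-gon and at most $l/2+1$ of its letters. Both events are exponentially unlikely in $l$.

This proves the first assertion. In a shortest presentation, no relator contains more than half of another, since it could then be shortened. By Lemma 3.4 with $\kappa=1/2$, all but $o(K_n)$ shortest presentations have only relators of length at least $(2-2\eta)\log_qn$. The second assertion now follows from (1). ∎

### 3.2 Dehn's algorithm

Until the end of Section 3, $R$ is typical, $G=\langle A\mid R\rangle$, and $n$ is large in terms of $r$ and $\eta$. By (T1) and (T2), all pieces have length at most $3\log_qn$. Moreover, uniformly:

- **(P1)** A piece of $w$ has length $o(|w|)$ if $w$ is long, or if both its occurrences are in short relators.
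- **(P2)** Every piece of $w$ has length at most $(\frac12-\eta')|w|$, for some $\eta'=\eta'(\eta)>0$.

A short relator may be a product of only three pieces, so Fact 2.1(1) does not apply. We prove a substitute. A *shell* of $w$ is a factor longer than $|w|/2$ if $w$ is short, and a factor of length at least $|w|-324\log_qn$ if $w$ is long.

**Lemma 3.5.** A non-empty cyclically reduced word that is trivial in $G$ is either a relator of $R$, or contains two disjoint shells as a cyclic word. The presentation is aspherical.

*Proof.* Consider a reduced diagram homeomorphic to a disc, with at least two cells, and suppress its vertices of degree 2. An arc of a cell has type $\mathsf B$, $\mathsf L$ or $\mathsf S$ according as it lies on the boundary, or has a long or a short cell on its other side. A *wedge* is a short cell whose arcs are, in cyclic order, $\mathsf{BLL}$ or $\mathsf{BLSL}$. Assign angles to corners as follows.

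- A corner adjacent to a boundary arc gets $90^\circ$.
- Any other corner of a long cell gets $170^\circ$.
- A corner of type $\mathsf{LL}$, $\mathsf{LS}$ or $\mathsf{SS}$ of a short cell gets $20^\circ$, $95^\circ$ or $120^\circ$ respectively.
- As an exception, the corners of type $\mathsf{LL}$ and $\mathsf{LS}$ of a wedge get $0^\circ$ and $90^\circ$. When such a corner is at an interior vertex, the adjacent corners of long cells get $180^\circ$.

The angles at a boundary vertex add up to at least $180^\circ$. At an interior vertex they add up to at least $360^\circ$. Indeed, in the absence of a wedge corner, the sum is at least $3\cdot120$, $170+2\cdot95$ or $2\cdot170+20$, according as there are zero, one or more long corners. A wedge corner of $0^\circ$ lies between two corners of $180^\circ$. A wedge corner of $90^\circ$ lies between a corner of $180^\circ$ and one of at least $90^\circ$.

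The curvature of a cell is $360^\circ$ minus the sum of its exterior angles. By the combinatorial Gauss–Bonnet formula, the curvatures of the cells add up to at least $360^\circ$. Let $D$ be a cell of positive curvature. It has at most one boundary arc.

Suppose that $D$ is long. Each of its $180^\circ$ corners is joined by an arc to a corner at a boundary vertex. Thus at least a third of its corners have exterior angle at least $10^\circ$, and $D$ has fewer than 108 arcs. By the bound on pieces, $D$ has a boundary arc, which is labeled by a shell.

Suppose that $D$ is short. Its exterior angles are at least $60^\circ$, so it has at most 5 arcs. If it had no boundary arc, then (P1) and (P2) would force three arcs of type $\mathsf L$. Each of their six ends contributes at least $80^\circ$, which is too much. So $D$ has one boundary arc, and hence at most 4 arcs. If two of them had type $\mathsf L$, then $D$ would either be a wedge, of curvature 0, or have exterior angles adding up to at least $180+160+85$. So at most one has type $\mathsf L$, and the boundary arc is labeled by a shell, by (P1) and (P2).

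In both cases the curvature of $D$ is at most $180^\circ$, so there are at least two such cells.

A reduced diagram with cyclically reduced boundary that is not a disc has at least two extremal disc components. Each of them provides a shell that is not interrupted by the cut vertex. This proves the first assertion.

The same angles show that there is no reduced spherical diagram, which implies asphericity [Ge]. ∎

It follows that every non-empty reduced word trivial in $G$ contains a shell. Hence Dehn's algorithm applies and $G$ is hyperbolic. By asphericity, $G$ is torsion-free and $\chi(G)=1-r+\#R\ge2$. In particular $G$ is neither free nor elementary.

### 3.3 Generating tuples

**Lemma 3.6.** Every epimorphism $F\to G$ lifts to an automorphism of $F$.

*Proof.* Let $\Gamma$ be given by Lemma 2.3, and suppose that it is not the rose. If a vertex has degree $2r$, then all the others have degree 2, and $\Gamma$ is a rose with at least one subdivided petal. In every case, each oriented edge begins at most $q(q-1)+1$ reduced paths of length 3. So $\Gamma$ and its connected subgraphs are thin.

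Let $u$ be the label of a loop as in Lemma 2.3(2). We shall contradict (T5).

Suppose first that $u$ contains a factor of a short relator $w$ of length at least $(1-\mu)|w|$, and let $p$ be the corresponding path. An arc traversed once by $p$ has length at most $\mu|w|$, by Lemma 2.3(3). An arc traversed twice is labeled by a piece, and satisfies the same bound by (P1). So $p$ uses at most $3r\mu|w|$ edges, contrary to (T5).

Suppose now that $u$ has no such factor. Let $G_0$ be the group presented by the short relators, which satisfy $C'(o(1))$. Let $u^*$ be a shortest word equal to $u$ in $G_0$. By Fact 2.1(1), no non-empty factor of $u$ or of $u^*$ is trivial in $G_0$. A reduced diagram over $G_0$ for the equality $u=u^*$ is therefore a chain of segments and discs. Fact 2.1(2) applies to each disc, and gives
$$u=g_0h_1g_1\cdots h_mg_m,\qquad u^*=g_0h_1^*g_1\cdots h_m^*g_m.$$
Here $h_i$ and $h_i^*$ are the two sides of the $i$-th cell, and their corresponding ends are joined by pieces, possibly empty. We have $|h_i|,|h_i^*|\le\log^2n$. Since $h_i$ is less than a fraction $1-\mu$ of its relator, (P1) gives $|h_i^*|\ge\mu\log_qn$.

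The word $u^*$ is non-empty and trivial in $G$, and it contains no shell of a short relator. So it contains a shell of a long relator $w$. Remove from the ends of this shell any incomplete $h_i^*$. The removed parts are pieces, so the remaining factor $v$ has length $|w|-O(\log n)$. By (T1) and (T3), the number $t$ of words $h_i^*$ inside $v$ satisfies
$$t\le n^{-\mu/2}|w|\log n,\qquad\text{so that}\qquad t\log^2n=o(|w|).$$

Let $p$ be the subpath of our loop whose label is obtained from $v$ by replacing each $h_i^*$ with $h_i$. This label is equal in $G$ to a word of length $O(\log n)$. Hence the arcs traversed once by $p$ have length at most $\mu|w|$.

If an arc is traversed twice, delete from it the edges that belong to some $h_i$ in either of the two traversals. What remains consists of at most $2t+1$ pieces. So the arc has length at most
$$t\log^2n+3(2t+1)\log_qn\le\mu|w|.$$

Again $p$ uses at most $3r\mu|w|$ edges. It reads at most $t+1$ disjoint factors of $w$, of total length $(1-o(1))|w|$. This contradicts (T5). ∎

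### 3.4 Proof of Proposition 3.3

A single short relator is enough to identify the lift. We use the fact, exploited for instance in [BV], that primitive elements avoid certain factors.

**Lemma 3.7.** Let $w'$ be a short relator of a typical presentation, and let $\varphi\in\operatorname{Aut}(F)$. If $\varphi(w')$ is trivial in $G$, then $\varphi$ is a relabeling composed with an inner automorphism.

*Proof.* Let $\Lambda$ be the largest translation length of $\varphi(c)$ in the Cayley tree, where $c$ ranges over the words $a$ and $ab$ with $a\ne b$ in $A$. Fix a word $c$ that attains it.

If the axes of $\varphi(a)$ and $\varphi(b)$ are disjoint, the bridge between them has length at most $\Lambda/2$ and lies on the axis of $\varphi(ab)$. Fix $a_1\in A$. By Helly's property for subtrees, some vertex of the axis of $\varphi(a_1)$ is within $\Lambda/2$ of the axes of all the $\varphi(a)$. After a conjugation, this vertex is 1.

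Then $|\varphi(a)|\le2\Lambda$. Moreover the path from 1 to the axis of $\varphi(a)$ follows the axis of $\varphi(a_1)$ and then a bridge. So $\varphi(a)$ is a product of at most 5 words, each of which is read on the axis of a primitive element. By Fact 2.2(2), none of these words contains $z^{\pm1}$.

Put $B=2r\Lambda$. Let $(x_i)_{i\in\mathbb Z}$ be the images under $\varphi$ of the successive vertices of the axis of $w'$. Let $\tau_i$ be the coordinate of the projection of $x_i$ on the axis of $\varphi(w')$. We have $|\tau_{i+1}-\tau_i|\le2\Lambda$. By Fact 2.2(3), each $x_i$ is within $B$ of that axis, and $\tau_j\ge\tau_i-B$ for $i<j$.

If the word read between positions $i$ and $j$ is $c^{6r+1}$, then $|\tau_j-\tau_i|\ge(6r+1)\Lambda-2B=B+\Lambda$, and hence $\tau_j-\tau_i\ge B+\Lambda$. Consequently, if the word between $i$ and $j$ contains $s$ disjoint occurrences of $c^{6r+1}$, then
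$$\tau_j-\tau_i\ge s\Lambda-B.\tag{3}$$

By Lemma 3.5, a shell $v$ of a relator of $R$ is read on the axis of $\varphi(w')$, say on the interval $[0,|v|]$. Note that $|v|\ge\log_qn$. Choose $i<j$ with $\tau_i\le0$ and $\tau_j\ge|v|$, and with $j-i$ minimal. Then $\tau_j-\tau_i\le|v|+4\Lambda$. Let $u$ be the word read between positions $i$ and $j$ on the axis of $w'$.

The segments $[x_h,x_{h+1}]$ with $i\le h<j$ cover $v$. So $v$ is covered by $5|u|$ factors that do not contain $z$. By (T4) for $v$, it follows that
$$|u|\ge\alpha|v|/5\ge|w'|^{1/3}.$$
Thus (T4) applies to $u$, and (3) gives
$$\alpha^2|v|\Lambda/5-2r\Lambda\le|v|+4\Lambda.$$
For large $n$, this implies $\Lambda\le6/\alpha^2$.

Add at most one letter to $u$ to make it cyclically reduced. Since $\Lambda$ and $B$ are bounded, the cyclic reduction of its image differs from $v$ by $O(1)$ letters at the ends. By (T4), both cyclic words are strictly minimal, and Fact 2.2(1) concludes the proof. ∎

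We now finish the proof of Proposition 3.3. By Lemma 3.6, an isomorphism $\langle A\mid R'\rangle\to G$ lifts to an automorphism of $F$. This automorphism maps the normal closure of $R'$ onto that of $R$. By Lemma 3.7, it is a relabeling up to conjugation. It remains to show that two typical presentations $R,R'$ with the same normal closure are equal.

Otherwise, let $w'$ be a shortest element of their symmetric difference, say $w'\in R'\setminus R$. By Lemma 3.5, $w'$ contains disjoint shells of relators $w_1,w_2\in R$. Neither $w_i$ lies in $R'$, by (P2) for $R'$. Hence $|w_i|\ge|w'|$, and $|w'|>(|w_1|+|w_2|)/2\ge|w'|$, a contradiction. ∎

## 4 An intermediate property

Since the shortest presentation is generically unique, its features are invariants of the group. Some of them have limit probabilities strictly between 0 and 1.

**Theorem 4.1.** Let $G$ be uniform in $\mathcal G_r(n)$ and let $R$ be a shortest presentation of $G$. As $n$ tends to infinity:

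1. Both $\#R$ and $\chi(G)$, centered by $\frac12\log n$ and divided by $\sqrt{\frac12\log n}$, converge in distribution to a standard Gaussian variable.
2. For $x\ge2$, the probability that all relators of $R$ have length at least $x\log_qn$ tends to $\sqrt{2/x}$.
3. For $0<\kappa\le1/2$, the probability that $R$ satisfies $C'(\kappa)$ tends to $\sqrt{2\kappa}$.

*Proof.* By the proof of Theorem 3.1, the distribution of $R$ up to relabeling is within $O(\eta)+o(1)$, in total variation, of that of a uniform typical presentation. Assertions 1 and 2 follow from equations (2) and (1) respectively, on letting $\eta$ tend to 0.

By (T2), a typical presentation whose relators have length at least $(1+\eta)\kappa^{-1}\log_qn$ satisfies $C'(\kappa)$. By Lemma 3.4, only $o(K_n)$ presentations satisfy $C'(\kappa)$ and have a relator of length at most $(1-\eta)\kappa^{-1}\log_qn$. So assertion 3 follows from assertion 2. ∎

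**Remark 4.2.** By Fact 2.1(1), at least a proportion $1/\sqrt3-o(1)$ of the groups in $\mathcal G_r(n)$ are linear over $\mathbb Z$. We have not proved that linearity is generic in this list.

## 5 All finitely presented groups

We now remove the bound on the number of generators. Let
$$t_r=\frac{(2r-1)^{N-r}}{2^rr!},\qquad T(N)=\sum_{r=1}^Nt_r.$$

**Theorem 5.1.** We have
$$(1-o(1))\frac{T(N)}{2N}\le|\mathcal G(N)|\le C\,\frac{T(N)}{\sqrt N},$$
and in particular $|\mathcal G(N)|^{1/N}\sim N/(e\log N)$.

For every $\varepsilon>0$, all but a proportion $O(N^{-1/3})$ of the groups in $\mathcal G(N)$ have a $C'(1/6)$ presentation, and have rank and first Betti number within a factor $1\pm\varepsilon$ of $N/(2\log N)$. Thus a generic finitely presented group is torsion-free, non-elementary hyperbolic and linear over $\mathbb Z$.

Put $\rho=\min(\varepsilon/2,1/100)$. Say that $r$ is *central* if it is within a factor $1\pm\rho$ of $N/(2\log N)$. For central $r$ we write $n=N-r$ and $\delta=n/r$, so that $1.9\log N\le\delta\le2.1\log N$. All estimates below are uniform over central $r$.

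The quantity
$$\log\frac{t_{r+1}}{t_r}=(N-r)\log\frac{2r+1}{2r-1}-\log\bigl(2(r+1)(2r+1)\bigr)$$
decreases with $r$. It equals $(2/x-2+o(1))\log N$ when $r\sim xN/(2\log N)$. Hence the terms $t_r$ outside any fixed relative window around $N/(2\log N)$ add up to at most $e^{-cN}T(N)$, for some $c>0$. It also follows that $\log T(N)=N\log N-N\log\log N-N+o(N)$.

Theorem 5.1 is a direct consequence of the next two propositions.

**Proposition 5.2.** We have $|\mathcal G(N)|=O(T(N)/\sqrt N)$. All but $O(N^{-7/5}T(N))$ of these groups have a $C'(1/6)$ presentation, and also a presentation with a central number of generators and at most $\sqrt N$ relators.

**Proposition 5.3.** The set $\mathcal G(N)$ contains at least $(1-o(1))T(N)/(2N)$ one-relator groups.

### 5.1 Few exceptional groups…

We prove Proposition 5.2 by counting presentations of minimal size, up to relabeling.

*Non-central $r$.* Suppose that exactly $r'\le r$ generators occur in the relators. The presentation is described by a partition of an integer at most $N-r$, and by a sequence of letters. The group $\Sigma_{r'}$ acts freely on these sequences. So there are at most $e^{O(\sqrt N)}(2r')^{N-r}/|\Sigma_{r'}|$ classes.

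If $r'<\sqrt N$, this is at most $e^{O(N)}N^{N/2}$. Otherwise it is at most $e^{O(\sqrt N)}t_{r'}(2r'-1)^{r'-r}$. When $r$ is not central, either $r'$ lies outside the window of relative width $\rho/2$, or $r-r'\ge\rho N/(4\log N)$. In all these cases the bound is exponentially smaller than $T(N)$.

From now on $r$ is central.

*Symmetric presentations.* Let $\sigma\in\Sigma_r$ move exactly $s\ge1$ generators. Consider the $\sigma$-orbits of relators that involve a moved generator. At most $Csj(2r)^{j/2}$ of these orbits have total length $j$. Indeed, an orbit with several elements is determined by a word of length at most $j/2$. A fixed relator is mapped to itself by a non-trivial rotation or by a reflection. It is determined by that symmetry and by one letter in each orbit of positions, and the at most two fixed positions carry moved letters.

Evaluating the generating series of sets of such orbits at $(8r)^{-1/2}$ shows that at most $e^{Cs}(8r)^{j/2}$ sets have total length $j$. The other relators of a $\sigma$-invariant presentation use only $r-s$ generators. If $s\le r/2$, Lemma 2.4(1) therefore bounds the number of $\sigma$-invariant presentations of length at most $n$ by
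$$e^{Cs}\frac{(q-2s)^n}{\sqrt n}\le e^{(C-\delta)s}\frac{q^n}{\sqrt n}.$$
If $s>r/2$, the bound is $e^{Cr}(q/2)^n$.

At most $(2r)^s$ relabelings move $s$ generators, and $|\Sigma_r|\le e^{0.51N}$. So the sum of these bounds over all $\sigma\ne1$ is $O(N^{-0.9}q^n/\sqrt n)$. By Burnside's lemma, a $\Sigma_r$-invariant set $\mathcal B$ of presentations of length at most $n$ has at most
$$\frac{|\mathcal B|}{|\Sigma_r|}+O(N^{-7/5}t_r)\tag{4}$$
orbits. Applied to all presentations, this gives the first assertion of the proposition.

*Regular presentations.* Call a presentation *regular* if:

- (a) no generator occurs twice in the relators of length at most 360, taken together;
- (b) there is no piece of length 3;
- (c) no relator of length at most 12 contains a piece of length 2;
- (d) there are at most $\sqrt N$ relators.

There are $O(q^{l+l'-h})$ pairs of relators of lengths $l,l'$ with a common factor of length $h$. For $l>360$, there are $O(lq^{l-3})$ relators of length $l$ with a repeated factor of length 3. For $l\le360$, there are $O(q^{l-1})$ relators with a repeated generator.

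Sum over the lengths, using Lemma 2.4(1) for the remaining relators and for (d). The number of irregular presentations of length at most $n$ is
$$O\Bigl(\frac1q+\frac{n^2}{q^3}+\frac n{q^2}+\sqrt n\,2^{-\sqrt N}\Bigr)\frac{q^n}{\sqrt n}=O(N^{-0.9})\frac{q^n}{\sqrt n}.$$
By (4), it remains to transform a regular presentation of minimal size into a $C'(1/6)$ presentation.

By minimality and (a), there is no relator of length 1 or 2. Write each relator of length at most 12 as $au^{-1}$, with $a\in A^{\pm1}$ and $2\le|u|\le11$. Eliminate $a$ by substituting the *block* $u$ for it.

By (a) and (c), no cancellation occurs, and the blocks in the new relators are exactly the occurrences of the words $u^{\pm1}$. A piece of length 55 in the new presentation would therefore come from a piece of length 3 in the old one. So the relators of length greater than 360 satisfy the $C'(1/6)$ inequality. The relators of length between 13 and 360 are unchanged and share no generator with a block. Their pieces still have length at most $2<13/6$. ∎

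### 5.2 … and many one-relator groups

Let $r$ be central and put $\beta=10^{-5}$. For a cyclic word and a set $Z\subseteq A^{\pm1}$, let $e(Z)$ be the number of turns with both ends in $Z$.

**Lemma 5.4.** With probability $1-o(1)$, a uniform cyclically reduced word $w$ of length $n$ has the following properties.

- **(W1)** It has no piece of length 3.
- **(W2)** Every generator occurs at least $\delta/20$ times, and all but $\beta r$ generators occur at least $(1-\beta)\delta$ times.
- **(W3)** For every $Z$, we have $e(Z)\le\frac\delta2|Z|\bigl(\frac{|Z|}{2r}+\beta\bigr)$.

For large $N$, every such word is strictly minimal.

*Proof.* We may work with a uniform reduced word. Property (W1) fails with probability $O(n^2/q^3)$.

After a prefix that does not end with $a^{\pm1}$, the next letter is $a^{\pm1}$ with probability at least $1/r$. So $a^{\pm1}$ occurs fewer than $m$ times with probability at most $\mathbb P(\mathrm{Bin}(n-m,1/r)<m)$. This is $O(N^{-3/2})$ for $m=\lceil\delta/20\rceil$, and $o(1)$ for $m=\lceil(1-\beta)\delta\rceil$. A union bound and Markov's inequality give (W2).

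For (W3), put $\theta=|Z|/(2r)$. Set aside the closing turn, and split the other turns according to the parity of their position. In each class, the number of turns inside $Z$ is dominated by $\mathrm{Bin}(\lceil n/2\rceil,|Z|^2/q^2)$. By Chernoff's bound, it exceeds $\frac\delta4|Z|(\theta+\beta/2)$ with probability at most $\exp(-c\delta|Z|\log(e/\theta))$, where $c=c(\beta)>0$. There are at most $(e/\theta)^{|Z|}$ sets of this size. Since $\delta\to\infty$, a union bound gives (W3).

To check strict minimality, let $a\in Z$. Replacing $(Z,a)$ by $(A^{\pm1}\setminus Z,a^{-1})$ if necessary, we may assume that $\theta\le1/2$. The number of edges leaving $Z$, minus the degree of $a$, is at least
$$\sum_{x\in Z\setminus\{a\}}\deg x-\delta|Z|(\theta+\beta).$$
By (W2), the sum is always at least $\delta|Z|/40$, and it is at least $0.9\,\delta|Z|$ when $\theta\ge1/100$. So the difference is positive for every $\theta\le1/2$. ∎

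**Lemma 5.5.** Let $N$ be large and let $w$ satisfy (W1)–(W3). Every epimorphism $F\to\langle A\mid w\rangle$ lifts to an automorphism of $F$.

*Proof.* The word $w$ is strictly minimal, hence not primitive, so the group is not free [LS, Proposition II.5.10]. Let $\Gamma$ be given by Lemma 2.3. By (W1) and Fact 2.1(1), some path $p$ in $\Gamma$ reads a factor of $w$ of length $n-9$. Every arc used by $p$ has length at most 9, by Lemma 2.3(3) if it is used once and by (W1) otherwise.

For a vertex $v$, let $Z_v$ be the set of labels of the oriented edges leaving $v$ that $p$ uses in either direction. Put $d_v=|Z_v|$. Then
$$\sum_vd_v\le54r,\qquad\sum_v\max(d_v-2,0)\le2r-2.\tag{5}$$
Let $o$ be a vertex where $d_v$ is largest. A turn read by $p$ at $v$ has both ends in $Z_v$. So (W3) and (5) give
$$\delta r-10\le\sum_ve(Z_v)\le\frac\delta2\Bigl(\frac{2rd_o+108r}{2r}+54\beta r\Bigr).$$
Thus $d_o\ge2r-54\beta r-55$. By (5), every other vertex has $d_v\le54\beta r+57$. Applying (W3) again, we get $e(Z_v)\le15\beta\delta d_v$ for $v\ne o$.

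Let $s$ be the number of generators that do not label a one-edge loop at $o$, and suppose that $s\ge1$. After removing the one-edge loops at $o$, the graph has rank at most $s$, and hence at most $3s+1\le4s$ arcs. So $\sum_{v\ne o}d_v\le72s$, and $p$ reads at most $1080\beta\delta s$ turns away from $o$.

On the other hand, each edge labeled by one of these $s$ generators has an end different from $o$. By (W2), $p$ therefore reads at least $\frac12(s\delta/20-11)$ turns away from $o$. Since $1080\beta<1/40$, this is a contradiction for large $N$.

Hence $s=0$. Being folded and connected, $\Gamma$ is the rose. ∎

*Proof of Proposition 5.3.* Let $w,w'$ be words as in Lemma 5.4, on central numbers $r,r'$ of generators, and suppose that they present isomorphic groups. The Euler characteristics of these groups are $2-r$ and $2-r'$, so $r=r'$.

By Lemma 5.5, an automorphism $\varphi$ of $F$ maps the normal closure of $w'$ onto that of $w$. By Magnus's theorem [LS, Proposition II.5.8], $\varphi(w')$ is conjugate to $w^{\pm1}$. By Fact 2.2(1), $w$ and $w'$ differ by a relabeling, a cyclic permutation and possibly an inversion.

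So each isomorphism class arises from at most $2n|\Sigma_r|$ of these words. Each central $r$ thus provides at least $(1-o(1))t_r/(2N)$ groups, and different values of $r$ provide different groups. Summing over $r$ proves the proposition. ∎

**Remark 5.6.** We expect the upper bound in Theorem 5.1 to give the true order of $|\mathcal G(N)|$. This would follow from an analogue of Proposition 3.3 for a central number of generators, which we do not have.

## References

[Ag] I. Agol, The virtual Haken conjecture, *Doc. Math.* 18 (2013).

[AO] G. Arzhantseva, A. Ol'shanskiĭ, The class of groups all of whose subgroups with lesser number of generators are free is generic, *Math. Notes* 59 (1996).

[BFH] M. Bestvina, M. Feighn, M. Handel, Laminations, trees, and irreducible automorphisms of free groups, *Geom. Funct. Anal.* 7 (1997).

[BMNVW] F. Bassino, A. Martino, C. Nicaud, E. Ventura, P. Weil, Statistical properties of subgroups of free groups, *Random Structures Algorithms* 42 (2013).

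[BV] J. Burillo, E. Ventura, Counting primitive elements in free groups, *Geom. Dedicata* 93 (2002).

[Ch] C. Champetier, Propriétés statistiques des groupes de présentation finie, *Adv. Math.* 116 (1995).

[Ge] S. Gersten, Reducible diagrams and equations over groups, in *Essays in Group Theory*, Springer, 1987.

[Gr] M. Gromov, Hyperbolic groups, in *Essays in Group Theory*, Springer, 1987.

[HW] F. Haglund, D. Wise, Special cube complexes, *Geom. Funct. Anal.* 17 (2008).

[Ka] I. Kapovich, Small cancellation stability and isomorphism rigidity for generic finitely presented groups, arXiv:2608.17238.

[KS1] I. Kapovich, P. Schupp, Genericity, the Arzhantseva–Ol'shanskii method and the isomorphism problem for one-relator groups, *Math. Ann.* 331 (2005).

[KS2] I. Kapovich, P. Schupp, Delzant's $T$-invariant, Kolmogorov complexity and one-relator groups, *Comment. Math. Helv.* 80 (2005).

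[KSS] I. Kapovich, P. Schupp, V. Shpilrain, Generic properties of Whitehead's algorithm and isomorphism rigidity of random one-relator groups, *Pacific J. Math.* 223 (2006).

[LQ] Y. Li, Y. Qiao, From almost tight $p$-group enumeration to 2-group domination among finite groups, arXiv:2610.14509.

[LS] R. Lyndon, P. Schupp, *Combinatorial Group Theory*, Springer, 1977.

[OA] OpenAI, A torsion-free hyperbolic group that is not residually finite, preprint, 2026.

[Ol] A. Ol'shanskiĭ, Almost every group is hyperbolic, *Internat. J. Algebra Comput.* 2 (1992).

[St] R. Strebel, Small cancellation groups, appendix to *Sur les groupes hyperboliques d'après Mikhael Gromov*, Birkhäuser, 1990.

[SX] N. Su, B. Xia, Almost all finite groups are 2-groups of class two, arXiv:2610.11092.

[Wh] J. H. C. Whitehead, On certain sets of elements in a free group, *Proc. London Math. Soc.* 41 (1936).

[Wi] D. Wise, Cubulating small cancellation groups, *Geom. Funct. Anal.* 14 (2004).
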